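\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\OO}{\operatorname{O}}
\let\ph=\varphi
\let\si=\sigma
\let\nor=\trianglelefteq

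\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmB}{Theorem}
\newtheorem{conjB}[thmB]{Conjecture}
\newtheorem{corB}[thmB]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simple modules and sectional rank]{On the Malle--Robinson bound\\
 for the number of simple modules in a block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Malle and Robinson conjectured that a $p$-block with defect groups of sectional
rank $s$ has at most $p^s$ simple modules. Using the recent proof of Alperin's
weight conjecture, we establish this for all finite groups and all primes
$p\ge5$, with strict inequality in positive defect.

\medskip
For every prime, and without the weight conjecture, we obtain the bound $p^{cs}$
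with an absolute constant $c$, and we show that a linear group on a finite vector
space $V\ne0$ of characteristic $p$ has fewer than $|V|$ $p$-regular classes.
\end{abstract}

\maketitle

\section{Introduction}

Brauer asked whether the number of ordinary irreducible characters in a
$p$-block $B$ is at most the order of a defect group $D$. A modular counterpart
of his question was put forward by Malle and Robinson \cite{MR}. Write $\ell(B)$
for the number of simple modules of $B$, and $s(B)=s(D)$ for the sectional rank
of $D$, so that $p^{s(D)}$ is the largest order of an elementary Abelian section.

\begin{conjB}[Malle--Robinson]   \label{conj:main}
 Every $p$-block $B$ of a finite group satisfies $\ell(B)\le p^{s(B)}$.
\end{conjB}

The main theorem of \cite{MR} proves this for $p$-solvable groups. That paper
also treats many blocks of nearly simple groups, Hollenbach \cite{Ho} added
almost all quasi-isolated blocks of exceptional groups, and a version for fusion
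systems was proposed in \cite{KLLS}. Malle and Robinson derived the case of
Abelian defect groups from Alperin's weight conjecture, and left open whether
the weight conjecture implies theirs in general. The weight conjecture is now
the main theorem of the preprint \cite{OAI}: for every block $B$ of every finite
group, $\ell(B)$ is the number of conjugacy classes of $B$-weights. Building on
this, our first main result settles Conjecture~\ref{conj:main} for all but two
primes:

\begin{thmB}   \label{thm:main}
 Let $p\ge5$ and let $B$ be a $p$-block of positive defect of a finite group.
 Then $\ell(B)<p^{s(B)}$.
\end{thmB}

The groups $\FF_{p^s}\rtimes\FF_{p^s}^\times$ show that this is optimal for all
$p$ and $s$. The strict inequality fails for $p=3$, see \cite[Rem.~5.4]{MR}.

Our second main result holds for all primes. For $p$-solvable groups it follows
from the solution of the $k(GV)$-problem \cite{kGV}, as in \cite[Lemma~2.1]{MR}.

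\begin{thmB}   \label{thm:lin}
 Let $V\ne0$ be a finite vector space of characteristic $p$. Then every subgroup
 of $\GL(V)$ has fewer than $|V|$ conjugacy classes of $p$-regular elements.
\end{thmB}

\begin{corB}   \label{cor:con}
 Let $p$ be any prime and $B$ a $p$-block of positive defect whose fusion system
 is constrained. Then $\ell(B)<p^{s(B)}$.
\end{corB}

We do not prove Conjecture~\ref{conj:main} in full for $p=2,3$. For these primes
we reduce it to a statement on quasi-simple groups (Remark~\ref{rem:red}), and
we show that it is correct up to a constant in the exponent:

\begin{thmB}   \label{thm:poly}
 There is an absolute constant $c$ such that $\ell(B)\le p^{c\,s(B)}$ for all
 primes $p$ and all $p$-blocks $B$ of finite groups.
\end{thmB}

The result of \cite{OAI} enters only through Lemma~\ref{lem:awc}. Thus
Theorem~\ref{thm:main} and Corollary~\ref{cor:con} depend on it, while
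Theorems~\ref{thm:lin} and~\ref{thm:poly} do not. All four use the
classification of finite simple groups.

The basic tool is an averaging argument for wreath products,
Proposition~\ref{prop:wr}. It gives Theorem~\ref{thm:lin} in
Section~\ref{sec:lin} and the reduction to quasi-simple groups in
Section~\ref{sec:red}. These groups are dealt with in Sections~\ref{sec:alt}
and~\ref{sec:Lie}.

\section{Counting commuting pairs}   \label{sec:pairs}

Fix a prime $p$. For a finite group $X$ let $k(X)$ be its class number and
$\ell(X)$ the number of its $p$-regular classes. For a finite $X$-set $\Theta$ put
$$\ell(X,\Theta)=\sum_{\theta\in\Theta/X}\ell(X_\theta).$$
Call a pair $(x,y)$ of group elements \emph{admissible} if $xy=yx$ and $x$ is
$p$-regular. If such a pair normalises $N$, and $N\langle x,y\rangle$ acts on
$\Theta$, set
$$\ph_N(x,y;\Theta)=\frac1{|N|}\sum_{(x',y')}|\Theta^{\langle x',y'\rangle}|,$$
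the sum being over the admissible pairs in $xN\times yN$. We omit $\Theta$ when
it is a point. By orbit counting, $\ph_N(x,y;\Theta)$ is the number of
$y$-stable $N$-orbits of pairs $(x',\theta)$ with $x'\in xN$ $p$-regular and
$\theta\in\Theta^{x'}$. In particular $\ph_N(1,1;\Theta)=\ell(N,\Theta)$.
Counting stable classes in this way goes back to Gallagher \cite{Ga}; see also
Keller \cite{Ke}.

\begin{lem}   \label{lem:pairs}
 Let $(x,y)$ be an admissible pair normalising $N$.
 \begin{enumerate}
  \item[\rm(a)] For $g\in\{xy_p,y_{p'}\}$ we have
   $\ph_N(x,y;\Theta)\le\ph_N(1,g;\Theta)\le\ell(N,\Theta)$.
  \item[\rm(b)] Let $M\le N$ be normal in $N\langle x,y\rangle$ and act
   trivially on $\Theta_1$. Then
   $$\ph_N(x,y;\Theta_1\times\Theta_2)\le
     \ph_{N/M}(xM,yM;\Theta_1)\,\max\ph_M(x',y';\Theta_2),$$
   with the maximum over the admissible pairs in $xN\times yN$.
 \end{enumerate}
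\end{lem}

\begin{proof}
(a) The map $(x',y')\mapsto(y'_{p'},x'y'_p)$ is an involution on admissible
pairs. It preserves the subgroup generated and commutes with reduction modulo
$N$. So, suppressing $\Theta$, we have $\ph_N(x,y)=\ph_N(y_{p'},xy_p)$. Replacing
the second argument by a power can only increase the number of stable orbits.
Hence $\ph_N(x,y)\le\ph_N(x,y_p)=\ph_N(1,xy_p)$ and
$\ph_N(x,y)\le\ph_N(y_{p'},1)=\ph_N(1,y_{p'})$, and both are at most
$\ph_N(1,1)$. For (b), sort the pairs by their images modulo $M$.
\end{proof}

In particular, if $M\nor G$ acts trivially on $\Theta_1$, then
\begin{equation}   \label{eq:gal}
 \ell(G,\Theta_1\times\Theta_2)\le\ell(G/M,\Theta_1)\,\ell(M,\Theta_2).
\end{equation}
Let $\kappa(X)$ be the product of the numbers $\ell(S)$ over the composition
factors $S$ of $X$. Then $\ell(X)\le\kappa(X)\le|X|_{p'}$, by \eqref{eq:gal} and
since $|S|_p$ divides the dimension of each projective $S$-module.

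\begin{prop}   \label{prop:wr}
 Let $X$ act on $\Theta\ne\emptyset$, and let $G\le X\wr\fS_n$ be transitive on
 the $n\ge2$ coordinates. Let $H$ be the stabiliser of one coordinate, and
 assume that it projects onto $X$ there. Suppose that
 $$\ell(Y,\Theta)\le m\ \text{ for all subnormal } Y\le X,\qquad
   3\kappa(X)|\Theta|\le m^2.$$
 If $\ell(H,\Theta^n)<m^n$, then $\ell(G,\Theta^n)<m^n$.
\end{prop}

\begin{proof}
Let $N$ be the kernel of $G$ on the coordinates and $T=G/N$. For an admissible
pair $(x,y)$ let $F=F(x,y)$ be the number of coordinates fixed by both elements.
We claim that
\begin{equation}   \label{eq:claim}
 \ph_N(x,y;\Theta^n)\le m^n\,3^{(F-n)/2}.
\end{equation}
Filter $N$ by its kernels on unions of orbits of $\langle x,y\rangle$. By
Lemma~\ref{lem:pairs}(b) it suffices to treat one orbit $O$. So let $M\le X^O$
have projections $M_i$ subnormal in $X$, and be normalised by an admissible pair
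$(x,y)$ which is transitive on $O$. If $|O|=1$, then $\ph_M(x,y;\Theta)\le m$ by
Lemma~\ref{lem:pairs}(a). If $|O|>1$, we need the bound $(m^2/3)^{|O|/2}$. A
transitive pair fixes at most $|\Theta|$ points of $\Theta^O$, so it is enough to
show that $\ph_M(x,y)\le\kappa(M_i)^{|O|/2}$.

In one $M_i$ choose a series of characteristic subgroups with characteristically
simple factors, transport it to the others by $\langle x,y\rangle$, and
intersect the products with $M$. By Lemma~\ref{lem:pairs}(b) we may replace $M$
by a factor of the resulting series. Then $M\le(S^a)^O$ with $S$ simple, the
projections are normal in $S^a$, and we need $\ph_M(x,y)\le\ell(S)^{a|O|/2}$.
Some $g\in\{xy_p,y_{p'}\}$ acts non-trivially on $O$. As $\langle x,y\rangle$ is
Abelian and transitive, $g$ has no fixed points, and so at most $|O|/2$ cycles.
By Lemma~\ref{lem:pairs}(a) it suffices to count the $g$-stable $p$-regular
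classes of $M$. If $S$ is Abelian, a fixed element is determined by one
coordinate from each cycle. Otherwise $M$ is a direct product of copies of $S$.
Each copy projects non-trivially to some coordinate, and at most $a$ of them to
any given one. So $g$ has at most $a|O|/2$ orbits on the copies, and a stable
class is determined by one component from each orbit. This proves
\eqref{eq:claim}.

Since the $n$ coordinate stabilisers are conjugate, for any $j>0$ we have
$$\ell(G,\Theta^n)-\frac1j\,\ell(H,\Theta^n)=\frac1{|G|}\sum_{(x,y)}
  \Big(1-\frac{F(x,y)}j\Big)\,|(\Theta^n)^{\langle x,y\rangle}|,$$
summed over the admissible pairs of $G$. Sort these by their images in $T$,
which has $|T|k(T)$ commuting pairs. Let $n\ge3$ and take $j=3$. For all integers
$F\ge0$ we have $3^{F/2}(1-F/3)\le2/\sqrt3$, and $k(T)\le3^{(n-1)/2}$ by Mar\'oti's
theorem \cite{Ma}. So by \eqref{eq:claim} the right hand side is at most
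$\frac23m^n$. For $n=2$ take $j=2$. Only the three non-trivial pairs of $T$
contribute, and we obtain at most $\frac12m^2$. In both cases the assertion
follows.
\end{proof}

We say that the action of a solvable group $X$ on $\Theta$ is
\emph{$m$-bounded} if
\begin{equation}   \label{eq:bdd}
 \ell(Y,\Theta)<m\ \text{ for all } Y\le X,\qquad 3|X|_{p'}|\Theta|\le m^2.
\end{equation}
This passes to subgroups, and to quotients by normal subgroups acting trivially.

\begin{cor}   \label{cor:wr}
 Let $X_i$ have an $m_i$-bounded action on $\Theta_i$, and let $n_i\ge1$. Then
 every subgroup $G$ of $\prod X_i\wr\fS_{n_i}$ satisfies
 $\ell(G,\prod\Theta_i^{n_i})<\prod m_i^{n_i}$.
\end{cor}

\begin{proof}
Use induction on the number of coordinates. If $G$ is intransitive on them, apply
\eqref{eq:gal}. If it is transitive on $n\ge2$ coordinates, replace $X_1$ by the
projection of a coordinate stabiliser $H$. As $H$ is intransitive,
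Proposition~\ref{prop:wr} applies.
\end{proof}

\begin{lem}   \label{lem:crit}
 Let $X$ be solvable and $\Delta$ a normal $p'$-subgroup with at most $u$ orbits
 on $\Theta$, where $u\ge3$. If $u|X|_{p'}<m$, then the action is $m$-bounded.
\end{lem}

\begin{proof}
Let $Y\le X$. The $\Delta$-orbit of $\theta$ contributes at most
$|\Delta:\Delta_\theta||\Delta_\theta|$ to $\ell(Y\cap\Delta,\Theta)$. So
\eqref{eq:gal} gives $\ell(Y,\Theta)\le|X/\Delta|_{p'}\,u|\Delta|<m$. Also
$3|X|_{p'}|\Theta|\le3u|X|_{p'}^2\le m^2$.
\end{proof}

\section{Proof of the linear case}   \label{sec:lin}

Let $q=p^f$, and let $\pi(n)$ be the number of partitions of $n$. Data on
individual simple groups are taken from \cite{Atl}.

\begin{lem}   \label{lem:simple}
 Let $R\le\GL_d(q)$ be quasi-simple and absolutely irreducible, with
 $R\ne\SL_d(q)$, and let $S=R/Z(R)$. Then
 $\ell(S)|\Out(S)|_{p'}\le(q^d-1)/(q-1)$.
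\end{lem}

\begin{proof}
First let $S$ be a quotient of a simply connected group of Lie type of rank $r$
over $\FF_{q_0}$, where $q_0=p^{f_0}$. Then $\ell(S)\le q_0^r$. Let $\nu$ be the
least dimension of a non-trivial irreducible module of the algebraic group, and
let $j=f_0/\gcd(f,f_0)$. Steinberg's tensor product theorem gives $d\ge\nu^j$
(see \cite[\S5.4]{KL}), whence
$$q^{d-1}\ge q_0^{(\nu^j-1)/j}\ge q_0^{\nu-1}.$$
Outside type $A$ we have $|\Out(S)|_{p'}\le q_0^{\nu-1-r}$, and we are done. In
types $A_r$ and ${}^2\!A_r$ with $r\ge2$ we have $|\Out(S)|_{p'}\le q_0^2$ and
$q^{d-1}\ge q_0^{r+2}$. The latter is clear if $j\ge2$. If $j=1$, then either
$d\ge r+3$, or $d=r+1$ and $q\ge q_0^2$ because $R\ne\SL_d(q)$. In type $A_1$ the
number to be estimated is at most $(q_0+1)(f_0)_{p'}$. This is at most $q_0^2$,
and at most $q_0^{3/2}$ for even $f_0$. As before $q^{d-1}\ge q_0^2$, unless
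$j=2$, in which case $f_0$ is even and $q^{d-1}\ge q_0^{3/2}$.

For the other simple groups with $d\le14$, the tables of \cite{HM} give the
following upper bounds for $\ell(S)|\Out(S)|_{p'}$:
$$\begin{array}{|l|cccccc|}
\hline
 d& 2& 3& 4& 5& 6\text{--}8& 9\text{--}14\\
\hline
 p=2& -& 6& 6& 24& 24& 318\\
 p>2& 10& 28& 40& 40& 318& 318\\
\hline
\end{array}$$
There is one exception, $\PSL_3(4)$ with $d=4$ and $q\ge9$, for which we use the
bound $120$. For odd $p$, the case $d=2$ requires $q\ge9$ and the case $d=3$
requires $q\ge5$. So the claim holds.

Now let $d\ge15$. We show $k(S)|\Out(S)|<2^d$. For sporadic groups and the Tits
group this number is at most $216$. For $\fA_n$ we have $n\le d+2$, and it is at
most $4\pi(d+2)$. For $S$ of Lie type let $Q$ be the number of semisimple classes
of the simply connected group. Then $Q\le2d+1$ by the Landazuri--Seitz bounds
\cite[Tab.~5.3.A]{KL}, $k(S)\le27.2\,Q$ by \cite[Thm.~1.1]{FG}, and
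$|\Out(S)|\le Q$. Finally $27.2(2d+1)^2<2^d$.
\end{proof}

We recall the standard structure of a primitive irreducible group $X\le\GL(W)$
over $\FF_p$, as used for the non-coprime $k(GV)$-problem in \cite{GM}. Let
$K\cong\FF_q$ be maximal among the subfields of $\End(W)$ normalised by $X$. Put
$d=\dim_KW$, $X_0=C_X(K)$ and $Z=X\cap K$, so $X/X_0$ is cyclic of order dividing
$f$. If $R\nor X$ lies in $X_0$, then primitivity and the maximality of $K$ force
$KR$ to be a full matrix algebra over $K$. It follows that $F^*(X_0)$ is a central
product of $Z$ and subgroups $R_1,\ldots,R_t$ with $R_i/Z$ minimal normal in
$X/Z$. Let $KR_i\cong M_{d_i}(K)$ and $X_i=X_0/C_{X_0}(R_i)\le\PGL_{d_i}(q)$. Then
$d_1\cdots d_t$ divides $d$, and $X_0/Z$ is a subdirect product of the $X_i$. Each
$R_i$ is of one of two types.
\begin{enumerate}
 \item[(E)] $d_i=r^a$ for a prime $r\mid q-1$, and $X_i=r^{2a}.H_i$ with
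  $H_i\le\Sp_{2a}(r)$ and $O_r(H_i)=1$. If $q=3$, then $H_i\le\OO_{2a}^\pm(2)$.
 \item[(S)] $R_i/Z\cong S^e$ with $S$ non-Abelian simple, and $d_i=\delta^e$. The
  kernel of $X_i$ on the $e$ factors is a subdirect product of $e$ almost simple
  subgroups of $\PGL_\delta(q)$ with absolutely irreducible socle $S$.
\end{enumerate}
Note that $f_{p'}(q-1)\le q^2/3$ for all $q$.

\begin{lem}   \label{lem:kappa}
 In this situation $3\kappa(X)\le|W|^2$.
\end{lem}

\begin{proof}
We have $\kappa(X)\le f_{p'}(q-1)\prod\kappa(X_i)$ and $1+\sum(d_i-1)\le d$. So it
suffices to show $\kappa(X_i)\le q^{2d_i-2}$.

In type (E) we have $|X_i|<r^{2a^2+3a}$, which is enough for odd $r$ with $r^a>3$,
and for $r=2$ with $a\ge4$. If $r^a=3$, then $|X_i|\le216<q^4$. If $r=2$ and
$a=1,2,3$, then $|X_i|\le24$, $11520$, $92897280$ respectively, which is enough
for $q\ge5$. For $q=3$ we use $|X_i|_{3'}\le8$, $640$, $286720$ instead.

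In type (S) each of the almost simple groups has $\kappa\le q^\delta$. This
follows from Lemma~\ref{lem:simple}, or from $\ell(S)\le q^{\delta-1}$ when
$S=\PSL_\delta(q)$. Hence $\kappa(X_i)\le e!\,q^{e\delta}\le q^{2\delta^e-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
We regard $V$ as an $\FF_p$-space and prove $\ell(X)<|V|$ for $X\le\GL(V)$ by
induction on $|V|$. Factoring out a normal $p$-subgroup does not change $\ell$.
If $X$ stabilises $0<V_1<V$, then $C_X(V_1)$ acts on $V/V_1$ with a $p$-group as
kernel, and \eqref{eq:gal} applies. If $X$ is irreducible and imprimitive, write
$V=W^n$, where the stabiliser of $W$ is primitive on $W$. This stabiliser is
reducible on $V$. So Proposition~\ref{prop:wr} applies, with $\Theta$ a point and
$m=|W|$, by induction and Lemma~\ref{lem:kappa}.

Now let $X$ be primitive, with notation as above. If $X$ is $p$-solvable, use
\cite[Lemma~2.1]{MR}. So assume that it is not; then $t\ge1$. By induction every
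subgroup of $\PGL_\delta(q)$ with $\delta<d$ has $\ell<q^\delta$. Moreover, an
almost simple subgroup of $\PGL_2(q)$ has $\ell\le q+1$, by
Lemma~\ref{lem:simple} or directly if it contains $\PSL_2(q)$.

Suppose that $d=d_1d'$ with $d'>1$. Then $C_{X_0}(R_1)\le\GL_{d'}(q)$, so
$\ell(X)<fq^{d'}\ell(X_1)$. This is less than $q^d$ unless $d_1=d'=2$. In that
case $X_1\le\fS_4$ or $X_1$ is almost simple, so $\ell(X_1)\le q+2\le q^2/f$, and
we are done again. Hence we may assume $d=d_1$, and $X_0/Z=X_1$.

\emph{Type} (E). Here $H=H_1$ is not $p$-solvable, so $d>3$. It suffices to show
$f_{p'}\ell(X_1)\le q^{d-1}$. This follows from
$\ell(X_1)\le r^{2a}|\Sp_{2a}(r)|_{p'}$, with the orthogonal groups in place of
$\Sp_{2a}(2)$ when $q=3$, unless $r=2$ and either $a\le3$, or $a=4$ and $q\le5$.
In these cases we use the lists of maximal subgroups in \cite{Atl}, together with
$O_2(H)=1$.

Let $a=4$. If $H$ contains $\Omega_8^\pm(2)$, then $k(H)\le106$. Otherwise
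$|H|_{3'}\le2|\Sp_6(2)|_{3'}=35840$ for $q=3$, and
$|H|_{5'}\le|\OO_8^-(2)|/5<8\cdot10^7$ for $q=5$. All these numbers are less than
$q^{15}/2^8$. If $a=3$, then $H$ is almost simple or embeds in $\fS_3\times\fS_6$.
So $k(H)\le33$, and $2^6\cdot33<3^7$. If $a=2$, then $H$ is one of
$\fA_5,\fS_5,\fA_6,\fS_6$ and $p\in\{3,5\}$. For $q\ge9$ the bound
$\ell(X_1)\le16\cdot11$ suffices. Otherwise use $\ell(X_1)\le\ell(H,\FF_2^4)$,
which holds by Clifford theory. A non-trivial pair fixes at most $8$ vectors, so
this is at most $89<5^3$. For $q=3$ the group $H\le\OO_4^-(2)\cong\fS_5$ has three
orbits, whose stabilisers have at most $7+5+6<3^3$ classes altogether.

\emph{Type} (S) \emph{with $e\ge2$.} We have
$\ell(X)\le f_{p'}(q-1)\,e!\,\gamma^e$, where $\gamma=q^\delta$ if $\delta\ge3$,
and $\gamma=q+1$ and $q\ge4$ if $\delta=2$. This is less than $q^{\delta^e}$.

\emph{Type} (S) \emph{with $e=1$.} Let $R=[R_1,R_1]$. The centraliser of $R$ in
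$\End_{\FF_p}(W)$ is a simple algebra with maximal subfield $K$, so it has a
faithful module of order $q$. Thus $\ell(C_X(R))\le q-1$ by induction. As
$X/C_X(R)$ is almost simple, Lemma~\ref{lem:simple} gives the result unless
$R=\SL_d(q)$. In that case the $p$-regular classes of $X_0$ are determined by their
characteristic polynomials. So there are fewer than $q^d$, and an element of
$X\setminus X_0$ stabilises at most $q^{d/2}$ of them. With $j=|X:X_0|$,
Lemma~\ref{lem:pairs}(a) yields
$$\ell(X)<\frac1j\big(q^d+(j^2-1)q^{d/2}\big)\le q^d,$$
since $j+1\le q\le q^{d/2}$.
\end{proof}

\section{Reduction to quasi-simple groups}   \label{sec:red}

Blocks are identified with their idempotents over an algebraically closed field
$\Bbbk$ of characteristic $p$. The fusion system of $B$ is denoted by $\cF_B$; we
refer to \cite{AKO} for background.

Let $b$ be a block of a quasi-simple group $L$, with defect group $P$. Let $\cO$
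be the stabiliser of $b$ in $\Out(L)$. Following Dade \cite{Da}, let $\cI\nor\cO$
consist of the classes of those automorphisms which are inner on the algebra
$\Bbbk Lb$. Put
$$\Gamma(b)=\cO/O_{p'}(\cI),\qquad m(b)=p^{s(P/Z(L)_p)}.$$
The group $\Gamma(b)$ is solvable and acts on $\IBr(b)$. We call $b$
\emph{$m$-bounded} if this action is. We call $b$ \emph{reduced} if
$P\not\le Z(L)$ and $O_p(\cF_b)\le Z(L)$; then $P$ is non-Abelian.

\begin{prop}   \label{prop:count}
 Let $B$ be a block of $G$ of positive defect. Assume that $O_{p'}(G)\le Z(G)$,
 and that all blocks of normal subgroups covered by $B$ are $G$-stable. Let
 $L_1,\ldots,L_t$ be the components of $G$, and $b_i$ the block of $L_i$ below
 $B$. If each $b_i$ is $m(b_i)^c$-bounded, where $c\ge1$, then
 $\ell(B)<p^{c\,s(B)}$.
\end{prop}

\begin{proof}
Put $Z=O_{p'}(G)$, $U=O_p(G)$, $E=L_1\cdots L_t$ and $V=U/\Phi(U)(U\cap E)$. A
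defect group of $B$ contains $UP_1\cdots P_t$, with $P_i$ a defect group of $b_i$.
This subgroup has the quotient $V\times\prod P_i/Z(L_i)_p$. Hence
$p^{s(B)}\ge|V|\prod m(b_i)$. The block $b$ of $E$ covered by $B$ has
$\Theta:=\IBr(b)=\prod\IBr(b_i)$.

The group $C=C_G(V)$ permutes the pairs $(L_i,b_i)$, and so maps to a product of
wreath products of the groups $\Gamma(b_i)$. Let $M\nor G$ be the kernel. A
$p'$-element of $C_C(E)$ centralises $U/\Phi(U)$, hence $F^*(G)=ZUE$, and so lies
in $Z$. Thus $C_C(E)=ZU$, and $M/F^*(G)$ is a $p'$-group. As $M$ centralises the
Frattini quotient $V$ of $UE/E$, we get $M/E=UE/E\times M_1/E$ with $M_1\nor G$ and
$M_1/E$ a $p'$-group.

All elements of $M_1$ act as inner automorphisms on $\Lambda=\Bbbk Eb$. So
$\Bbbk M_1b=\Lambda\otimes_{Z(\Lambda)}\Lambda'$, where $\Lambda'$ is the
centraliser of $\Lambda$, and the blocks of $M_1$ covering $b$ are the blocks of
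$\Lambda'$. Modulo the nilpotent central elements of $\Lambda$, the algebra
$\Lambda'$ is a twisted group algebra of $M_1/E$, hence semisimple. So each block
of $\Lambda'$ has just one simple module. Therefore lying over defines a
$G$-equivariant bijection between $\Theta$ and the irreducible Brauer characters
of the block of $M_1$ covered by $B$. Now $M/M_1$ is a normal $p$-subgroup of
$G/M_1$ acting trivially on $\Theta$. Clifford theory and \eqref{eq:gal} give
$$\ell(B)\le\ell(G/M_1,\Theta)=\ell(G/M,\Theta)\le\ell(G/C)\,\ell(C/M,\Theta).$$
By Theorem~\ref{thm:lin} and Corollary~\ref{cor:wr} this is at most
$|V|\prod m(b_i)^c$. The inequality is strict, since $V\ne1$ or $t\ge1$.
\end{proof}

For the first part of the next lemma compare Kessar and Stancu \cite{KS}.

\begin{lem}   \label{lem:sub}
 Let $N\nor G$ and let the block $B$ of $G$ cover the block $b$ of $N$. There are
 maximal subpairs $(D,e_D)$ of $B$ and $(P,e'_P)$ of $b$ with $P=D\cap N$, such
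 that the subpairs below them satisfy $e_Re'_R\ne0$ for all $R\le P$. If $b$ is
 $G$-stable, then $O_p(\cF_b)\le O_p(\cF_B)$.
\end{lem}

\begin{proof}
Given $(D,e_D)$, choose a block $e'_P$ of $C_N(P)$ covered by $e_P$. Then
$(P,e'_P)$ is a maximal subpair of a conjugate of $b$, and we may assume of $b$
itself. Choose a primitive idempotent $j\in(\Bbbk N)^P$ with
$\Br_P(j)e_Pe'_P\ne0$, and a primitive summand $i\in(\Bbbk G)^P$ of $j$ with
$\Br_P(i)e_P\ne0$. By the definition of inclusion of subpairs, both $e_R$ and
$e'_R$ act as the identity on $\Br_R(i)\ne0$. So $e_Re'_R\ne0$.

Let $b$ be $G$-stable and $Q$ a term of the upper central series of $O_p(\cF_b)$.
Then $Q$ is strongly closed in $\cF_b$ and normalised by $N_G(P,e'_P)$. Suppose
that $g\in G$ conjugates $(x,e_x)$ to $(y,e_y)$, with $x\in Q$ and $y\in D$. Then
$y\in P$. The blocks covered by $e_y$ are conjugate under $C_G(y)$, so we may
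assume that $g$ also sends $e'_x$ to $e'_y$. As $G=N\,N_G(P,e'_P)$, we get
$y\in Q$. Thus $O_p(\cF_b)$ has a central series of subgroups strongly closed in
$\cF_B$, and so is normal in $\cF_B$ by \cite[Prop.~I.4.6]{AKO}.
\end{proof}

\begin{lem}   \label{lem:awc}
 Let $Q=O_p(\cF_B)$ and $H=N_G(Q,e_Q)$. Then the block $e_Q$ of $H$ has the same
 defect group and the same number of simple modules as $B$.
\end{lem}

\begin{proof}
The block $e_Q$ of $H$ has fusion system $N_{\cF_B}(Q)=\cF_B$. The number of
classes of $B$-weights is a sum over the classes of centric radical subgroups $R$
of $\cF_B$. Its terms count the defect zero characters of $N_G(R,e_R)/R$ lying over
$e_R$ (see \cite[\S IV.5]{AKO}). Each such $R$ contains $Q$, and
$N_G(R,e_R)\le H$. So both blocks have the same number of classes of weights. Now
apply \cite{OAI} to both.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:con}]
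Here $Q\ne1$ is centric, so the block $e_Q$ of $C_G(Q)$ has one simple module.
Hence $\ell(B)\le\ell(H/C_G(Q))<|Q/\Phi(Q)|$ by Lemma~\ref{lem:awc} and
Theorem~\ref{thm:lin}.
\end{proof}

\begin{thm}   \label{thm:red}
 Let $c\ge1$. Assume that every reduced $p$-block $b$ of a quasi-simple group is
 $m(b)^c$-bounded. Then $\ell(B)<p^{c\,s(B)}$ for all $p$-blocks $B$ of positive
 defect. If the assumption holds for all $b$ of non-central defect, then
 Lemma~\ref{lem:awc} is not needed.
\end{thm}

\begin{proof}
Choose a counterexample with $|G:Z|$ minimal, where $Z=O_{p'}(Z(G))$. By the
Fong--Reynolds theorem, all blocks of normal subgroups covered by $B$ are
$G$-stable. Suppose that $B$ covers a nilpotent block of $N\ge Z$ with defect
group $Q$. By \cite{KP}, $B$ is Morita equivalent to a block with the same defect
group of a central $p'$-extension of a group of order $|Q||G:N|$. So $N=ZQ$. It
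follows that $O_{p'}(G)=Z$ and that no block $b_i$ of a component has central
defect. This already gives the last assertion, by Proposition~\ref{prop:count}.

By Lemma~\ref{lem:awc} and minimality, $O_p(\cF_B)\nor G$. Lemma~\ref{lem:sub},
applied to $L_i\nor E$ and to $E\nor G$, shows that
$O_p(\cF_{b_i})\le O_p(G)\cap L_i\le Z(L_i)$. So all $b_i$ are reduced, and
Proposition~\ref{prop:count} gives a contradiction.
\end{proof}

\begin{rem}   \label{rem:red}
(a) If we allow $\ell(Y,\Theta)\le m$ in \eqref{eq:bdd}, the same proofs yield
$\ell(B)\le p^{c\,s(B)}$. With $c=1$ this reduces Conjecture~\ref{conj:main} to
quasi-simple groups for $p=2,3$ as well.

(b) It suffices to consider universal covering groups $L$. Indeed, let $\hat b$ be
the block of such a group dominating $b$. Then $\IBr(\hat b)=\IBr(b)$ and
$m(\hat b)=m(b)$, the group $\Gamma(b)$ is a section of $\Gamma(\hat b)$, and
$\hat b$ is reduced if $b$ is.
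\end{rem}

To prove Theorem~\ref{thm:main} it remains to show that for $p\ge5$ every reduced
block $b$ is $m(b)$-bounded. The Suzuki, Ree and Tits groups, and the groups of
Lie type with exceptional Schur multiplier, have Abelian Sylow $p$-subgroups for
$p\ge5$, and so have no reduced blocks. The other groups are treated in
Propositions~\ref{prop:alt}, \ref{prop:def}, \ref{prop:gen}, \ref{prop:SL}
and~\ref{prop:E8}.

\section{Alternating and sporadic groups}   \label{sec:alt}

As in \cite{MR}, let $k(a,w)$ be the number of $a$-tuples of partitions of total
size $w$.

\begin{lem}   \label{lem:part}
 If $w\ge p\ge5$, then $3(p-1)\,k(p-1,w)\le p^w$.
\end{lem}

\begin{proof}
Evaluating the generating function $\prod_j(1-x^j)^{-a}$ at $x=1/2$ gives
$k(a,w)\le2^w(7/2)^a$. This suffices if $p\ge11$ or $w\ge9$. The remaining values
are $k(4,w)=252$, $574$, $1240$, $2580$ for $5\le w\le8$, and $k(6,w)=6372$,
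$15525$ for $w=7,8$.
\end{proof}

\begin{prop}   \label{prop:alt}
 Let $p\ge5$. Every reduced block $b$ of a covering group $L$ of an alternating or
 sporadic group is $m(b)$-bounded.
\end{prop}

\begin{proof}
Here $|\Gamma(b)|\le2$. In the alternating case $b$ has weight $w\ge p$, and
$m(b)\ge p^w$ and $\ell(b)\le2k(p-1,w)$, see the proof of \cite[Prop.~5.2]{MR}. So
Lemmas~\ref{lem:part} and~\ref{lem:crit} apply.

For sporadic groups, \cite[Prop.~5.3]{MR} gives $\ell(B)<p^{s(B)}$ for all blocks
$B$ of positive defect of $L$ and of its extensions $L.2$. If $|\Gamma(b)|=2$,
then only one block $B$ of $L.2$ covers $b$. (The difference of two such blocks
would be a central unit of $\Bbbk(L.2)b$ supported outside $L$, making the
automorphism inner on $\Bbbk Lb$.) Then $\ell(\Gamma(b),\IBr(b))=\ell(B)<m(b)$. The
second condition in \eqref{eq:bdd} holds since $m(b)\ge25$.
\end{proof}

\section{Groups of Lie type}   \label{sec:Lie}

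In this section $L=\bG^F$, with $\bG$ simple and simply connected and $F$ a
Frobenius endomorphism for an $\FF_q$-structure. We write $P$ for a defect group
of $b$, and $\Gamma=\Gamma(b)$, $m=m(b)$, $\Theta=\IBr(b)$.

\subsection{Defining characteristic}

\begin{prop}   \label{prop:def}
 If $q=p^f$ with $p\ge5$, then every reduced block $b$ of $L$ is $m$-bounded.
\end{prop}

\begin{proof}
The group $P$ is a Sylow $p$-subgroup, and $\ell(b)<q^r$ with $r$ the rank of
$\bG$. In types $A_1$ and ${}^2\!A_2$ distinct Sylow $p$-subgroups intersect
trivially, so $b$ is not reduced. In all other types $|\Out(L)|\le q^2$.

Leave aside $A_2$ for the moment. Consider the Abelian unipotent radicals of
parabolic subgroups, and the Abelianised radical of the normaliser of a long root
subgroup. They show that $m\ge q^{r+2}$, except in types $B_2$, $A_3$ and
${}^2\!A_3$, where $m\ge q^{r+1}$. In these three types every $Y\le\Out(L)$ has
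$k(Y)\le q$, because either $|\Out(L)|\le q$ or $Y$ lies in a dihedral group of
order~$8$. Since $\ell(Y,\Theta)\le k(Y)\ell(b)$, both conditions in
\eqref{eq:bdd} follow.

Now let $L=\SL_3(q)$ and $d=\gcd(3,q-1)$. Then $m\ge q^2$, and $\Theta$ consists
of $(q^2-1)/d$ of the $q$-restricted weights. As $|\Out(L)|\le6f$, the second
condition in \eqref{eq:bdd} holds. Diagonal automorphisms act trivially on
$\Theta$. The field and graph automorphisms permute the $2f$ $p$-adic digits of a
weight regularly, so a non-trivial one fixes at most $q-1$ weights other than the
Steinberg weight. If $Y\le\cO$ has order $j\le2f$ modulo diagonal automorphisms,
then
$$\ell(Y,\Theta)\le\frac1j\big(q^2-1+(j^2-1)d(q-1)\big).$$
This is at most $q^2-1$ when $(j+1)d\le q+1$, which holds for $q\ne7$. For $q=7$
we have $Y\le\fS_3$ and $\ell(Y,\Theta)\le3\cdot16<49$.
\end{proof}

\subsection{Automorphisms}

Let $A$ be a characteristic subgroup of $P$ with $C_P(A)\le A$, and let $(A,e_A)$
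be the corresponding subpair. Put $W=\Aut_{\cF_b}(A)$, and let $\hat W\le\Aut(A)$
be induced by the stabiliser of $(A,e_A)$ in $\Aut(L)$. The following is a variant
of a result of Dade and Murai, see \cite{Da,Mu}.

\begin{lem}   \label{lem:aut}
 There is a series $\cO_0\nor\cO_1\nor\cO$ such that $\cO/\cO_1\cong\hat W/W$, the
 group $\cO_1/\cO_0$ embeds in $\Hom(W,\Bbbk^\times)$, and all $p'$-elements of
 $\cO_0$ lie in $\cI$. If $p\ge5$, then
 \begin{equation}   \label{eq:Gamma}
  |\Gamma|_{p'}\le|\hat W:W|_{p'}\,|\cO_1:\cO_0|.
 \end{equation}
 For $p\le3$ the same holds with an extra factor $6$ on the right.
\end{lem}

\begin{proof}
By the Frattini argument the stabiliser of $(A,e_A)$ maps onto $\cO$. Let $\cO_1$
be the image of the subgroup centralising $A$, and let $\si$ lie in this subgroup.
The block $e_A$ has central defect group, so modulo its radical
$\Bbbk C_L(A)e_A$ is a matrix algebra $R$. Let $u\in R^\times$ induce $\si$. In the
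crossed product, $u^{-1}\si$ spans the centraliser of $R$ in $R\si$. Hence
$W=N_L(A,e_A)/C_L(A)$ acts on it by a linear character $\omega_\si$. This is
multiplicative in $\si$ and trivial for inner $\si$. Let $\cO_0$ be the kernel of
the resulting map $\cO_1\to\Hom(W,\Bbbk^\times)$.

Let $\si$ have order $n$ prime to $p$, with $\omega_\si=1$, and work in
$L\rtimes\langle\si\rangle$. The $n$ blocks of $C_L(A)\langle\si\rangle$ covering
$e_A$ are all stable under $N_L(A,e_A)$. Since $N_L(P)\le N_L(A)$, the theorems of
Harris--Kn\"orr and Fong--Reynolds show that $n$ blocks of $L\langle\si\rangle$
cover $b$. They are permuted regularly by the linear characters of
$\langle\si\rangle$. So a suitable linear combination of them is a central unit
lying in $\Bbbk Lb\,\si$, and $\si$ is inner on $\Bbbk Lb$.

Finally, $\cI$ centralises $Z(L)_p$, since this group embeds in the centre of
$\Bbbk Lb$. So $\cI$ centralises the Sylow $p$-subgroup of the group of outer
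diagonal automorphisms. From the structure of $\Out(L)$, it follows that $\cI$ has
a normal $p$-complement if $p\ge5$. For any $p$ the same holds for its
intersection with the group generated by diagonal and field automorphisms, which
has index at most~$6$. This gives the last two assertions.
\end{proof}

\subsection{Non-defining characteristic}   \label{sub:cross}

Let $p\ge5$ not divide $q$, and let $b$ be reduced. Embed $\bG$ regularly in a
group $\tilde\bG$ with connected centre. Let $\tilde b$ be a block of
$\tilde L=\tilde\bG^F$ covering $b$, in the union of Lusztig series
$\cE_p(\tilde L,s)$ of a semisimple $p'$-element $s$. Let $e$ be the order of $q$
modulo $p$. For odd good $p$ (and $p\ne3$ in type ${}^3\!D_4$) the following is
known.
\begin{enumerate}
 \item[(1)] There are a connected reductive group $\bH$, dual to the centraliser of
  $s$, and a unipotent block $b_H$ of $H=\bH^F$, such that $\tilde b$ and $b_H$
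  have isomorphic defect groups and fusion systems. The set
  $\Irr(\tilde b)\cap\cE(\tilde L,s)$ is in bijection with the set of unipotent
  characters of $b_H$ \cite[Thm.~1.4 and \S\S2.2--2.3]{En13}. It is a basic set for
  $\tilde b$ \cite{GH}.
 \item[(2)] The block $b_H$ is labelled by a unipotent $e$-cuspidal pair
  $(\bK,\lambda)$, with relative Weyl group $W^\circ$, and has $k(W^\circ)$
  unipotent characters. The group $\tilde A=Z(\bK)^F_p$ is normal in a defect group
  $\tilde P$. Its automiser in the fusion system is $W^\circ$, and
  $\tilde P/\tilde A$ is a Sylow $p$-subgroup of $W^\circ$ \cite{BMM,CE94}.
\end{enumerate}
Thus $\ell(\tilde b)=k(W^\circ)$. The only case with $p$ bad is $L=\tilde L=E_8(q)$
with $p=5$. If $s$ is not isolated there, then by \cite[Thm.~7.7]{BDR} the block $b$
is Morita equivalent to a block with the same fusion system of a proper Levi
subgroup. This Levi subgroup has connected centre and $5$ is good for it, so (1)
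and (2) still apply. We postpone the isolated case to Proposition~\ref{prop:E8}.

We have $W^\circ=\prod W_i$, with one factor for each product $\bH_i$ of an
$F$-orbit of simple components of $\bH$. Let $W_1,\ldots,W_n$ be the factors of
order divisible by $p$. By \cite{BMM} they are among the reflection groups in the
following table.
$$\begin{array}{|l|l|c|}
\hline
 W_i& \text{conditions}& \dim V_i\\
\hline
 G(h,1,w),\ G(h,2,w)& 2\le h,\ h\mid p-1,\ w\ge p& w\\
 \fS_w& w\ge p& \ge w-2\\
 W(E_w)& w=6,7,8& w\\
\hline
\end{array}$$
Here $V_i$ is the non-trivial composition factor of the reflection module over
$\FF_p$. We need some properties of these groups.

The subgroup $J_i=O^{p'}(W_i)$ equals $[W_i,W_i]$ and is perfect. The module $V_i$
is faithful, and absolutely irreducible for $J_i$. A non-trivial $p$-element has a
Jordan block of size at least $p-2\ge3$ on it. Let $A_i$ be the group of rational
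$p$-elements in the centre of the image of $\bK$ in the adjoint quotient of
$\bH_i$. Its socle as a $J_i$-module is $V_i$. This is clear if the reflection
module is irreducible. Otherwise $W_i=\fS_w$, and $A_i$ is the quotient of a
permutation module by its fixed points.

The normaliser $N_i$ of $J_i$ in $\GL(V_i)$ is $\FF_p^\times G(h,1,w)$ in the first
row, as it permutes the eigenlines of the diagonal subgroup of $J_i$. In the other
rows it is $\FF_p^\times W_i$. So $N_i/J_i$ is Abelian, of order dividing $2(p-1)$
and of exponent dividing $p-1$. Finally,
\begin{equation}   \label{eq:kW}
 3(p-1)\,k(W_i)\le|V_i|.
\end{equation}
In the first row this follows from Lemma~\ref{lem:part}, because
$k(W_i)\le k(h,w)$. (For $G(h,2,w)$ with $w$ even the class number is
$\frac12k(h,w)+\frac32k(\frac h2,\frac w2)$.) In the other rows use
$\pi(w)\le2^{w-2}$ and $k(W(E_w))\le112$.

Choose subpairs as in Lemma~\ref{lem:sub}, so that $P=\tilde P\cap L$. Put
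$A=\tilde A\cap L$ and $J=J_1\times\cdots\times J_n$. As $P$ is non-Abelian,
$n\ge1$. The group $W^\circ$ acts faithfully on $A\ge[\tilde A,W^\circ]$, and so
equals $\Aut_{\cF_{\tilde b}}(A)$.

\begin{lem}   \label{lem:A}
 The subgroup $A$ is characteristic and self-centralising in $P$. We have
 $J=O^{p'}(W)$, the group $\hat W/J$ is solvable, and $C_A(J)\le Z(L)$.
\end{lem}

\begin{proof}
The group $P/A$ acts faithfully on $A$, and none of its non-trivial elements acts
quadratically. So $A$ contains all Abelian normal subgroups of $P$, which proves
the first claim.

Let $R\le P$. The blocks of $C_{\tilde L}(R)$ covering $e'_R$ are permuted
transitively by $\Hom(\tilde L/L,\Bbbk^\times)$. The group $N_L(R,e'_R)$ commutes
with this action, so it acts on them through an Abelian $p'$-group. Thus
$\Aut_{\cF_b}(R)$ has a normal subgroup with Abelian $p'$-quotient contained in
$\Aut_{\cF_{\tilde b}}(R)$. Conversely, $\Aut_{\cF_{\tilde b}}(R)$ is induced by
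elements fixing $e'_R$, so its derived subgroup lies in $\Aut_{\cF_b}(R)$. Taking
$R=A$ we get $J=O^{p'}(W)$, and that $W/J$ is solvable. So is $\hat W/W$, by
Lemma~\ref{lem:aut}.

Let $H_0=C_H(\bH_1\cdots\bH_n)\nor H$. Since $J_i$ has no non-trivial fixed points
on $A_i$, we have $C_{\tilde A}(J)\le H_0$. Conversely, $\tilde P\cap H_0$ has
trivial image in $W^\circ$ and is centralised by $J$. So
$C_{\tilde A}(J)=\tilde P\cap H_0$ is strongly closed in
$\cF_{b_H}=\cF_{\tilde b}$. By Alperin's fusion theorem, $\cF_b$ is generated by
$\Aut_{\cF_b}(P)$ and the groups
$O^{p'}(\Aut_{\cF_b}(R))\le\Aut_{\cF_{\tilde b}}(R)$. Hence $C_A(J)$ is strongly
closed in $\cF_b$. Being Abelian, it is normal in $\cF_b$, and so lies in $Z(L)$ as
$b$ is reduced.
\end{proof}

\begin{prop}   \label{prop:gen}
 In this situation, if $p\nmid|Z(L)|$, then $b$ is $m$-bounded.
\end{prop}

\begin{proof}
Here $C_A(J)=1$. So $A$ embeds in $A_1\times\cdots\times A_n$, and $W_i=1$ for
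$i>n$. As $[A,J_i]\ne1$, the socle of the $J$-module $A$ is
$V_1\oplus\cdots\oplus V_n$. In particular $m\ge\prod|V_i|$.

A $p'$-element $\si\in\hat W$ which acts trivially on this socle centralises $J$.
Then $[A,\si]$ is a $J$-submodule meeting the socle trivially, so $\si=1$. Thus the
kernel $Q$ of $\hat W$ on the socle is a $p$-group. The group $\hat W$ permutes the
$V_i$. Let $\hat W_0$ be the kernel and $\Pi\le\fS_n$ the image of this action. As
$\Pi$ is solvable, $|\Pi|\le24^{(n-1)/3}\le3^{n-1}$ by \cite{Di}. Moreover
$\hat W_0/QJ$ embeds in $\prod N_i/J_i$.

Put $W_0=W\cap\hat W_0$ and $\Sigma_1=\hat W_0/QW_0$, and let $\Sigma_2$ be the
image of $\cO_1/\cO_0$ in $\Hom(W_0,\Bbbk^\times)=\Hom(QW_0/QJ,\Bbbk^\times)$. By
\eqref{eq:Gamma},
$$|\Gamma|_{p'}\le|\Pi|\,|\Sigma_1|\,|\Sigma_2|,$$
and $|\Sigma_1||\Sigma_2|$ divides $(2(p-1))^n$. Now $L$ is not of type $D_4$, since
$P$ is non-Abelian. So $\Out(L)$ has a metacyclic subgroup of index at most~$2$.
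The groups $\Sigma_1,\Sigma_2$ are sections of $\cO/\cO_1$ and $\cO_1$ respectively,
of exponent dividing $p-1$. Hence $|\Sigma_1||\Sigma_2|\le2(p-1)^4$, and together
they need at most five generators.

If $n=3$, this rules out $|\Sigma_1||\Sigma_2|=(2(p-1))^3$. For otherwise
$\prod N_i/J_i$ would be an extension of a group isomorphic to $\Sigma_2$ by
$\Sigma_1$, while each $N_i/J_i$ would have a non-cyclic Sylow $2$-subgroup. So for
$n=1$, $2$, $3$ and $n\ge4$ respectively, $|\Gamma|_{p'}$ is at most
$$2(p-1),\qquad 8(p-1)^2,\qquad 24(p-1)^3,\qquad 2\cdot3^{n-1}(p-1)^4.$$
In all cases $|\Gamma|_{p'}<(3(p-1))^n$.

The diagonal automorphisms give a normal $p'$-subgroup $\Delta$ of $\Gamma$. It has
at most $u=\ell(\tilde b)=\prod k(W_i)$ orbits on $\Theta$. By \eqref{eq:kW} we have
$u|\Gamma|_{p'}<\prod|V_i|\le m$, and Lemma~\ref{lem:crit} applies.
\end{proof}

\begin{prop}   \label{prop:SL}
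 In the same situation, if $p$ divides $|Z(L)|$, then $b$ is $m$-bounded.
\end{prop}

\begin{proof}
Now $L=\SL_N(\epsilon q)$ with $\epsilon=\pm1$ and $p\mid q-\epsilon$, where the
negative sign denotes the unitary group. Take $\tilde L=\GL_N(\epsilon q)$. Then
$H=\prod\GL_{w_i}((\epsilon q)^{f_i})$, the block $b_H$ is principal, and
$W^\circ=\prod\fS_{w_i}$. The group $\tilde A$ is the Sylow $p$-subgroup of the
diagonal torus, of rank $w=\sum w_i$. So $m\ge p^{w-2}$. By Lemma~\ref{lem:A} the
group $C_{\tilde A}(J)$ has rank at most~$2$. Hence $(w_i)$ is $(w)$, or $(w-1,1)$,
or $(w_1,w_2)$ with $w_1,w_2\ge p$.

In each case $\Omega_1(A)$ has $w$ distinct eigenspaces on the natural module. An
automorphism of $L$ stabilising $A$ permutes them, and so acts on $\Omega_1(A)$ as a
permutation of the $w$ coordinates followed by a power map. By \eqref{eq:Gamma},
$$|\Gamma|_{p'}\le|\hat W:J|_{p'}\le(p-1)\,|N_{\fS_w}(J):J|.$$
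This is at most $2(p-1)$ if $n=1$, and at most $8(p-1)$ if $n=2$.

The irreducible Brauer characters of $\tilde b$ are labelled by tuples of partitions
$\mu_i$ of the $w_i$. By Kleshchev--Tiep \cite{KT} and Denoncin \cite{De}, the
$p$-part of the number of constituents of the restriction to $L$ divides all parts
of all the conjugate partitions $\mu_i'$. Let $\Delta\le\Gamma$ be induced by the
diagonal automorphisms of $p'$-order. It follows that $\Delta$ has at most
$u=w\prod\pi(w_i)$ orbits on $\Theta$. If $w=5$ we may take $u=6+5$.

If $w\le6$, then $p=5$ and $n=1$, and $u|\Gamma|_{p'}$ is at most $88<5^3$ for $w=5$
and $528<5^4$ for $w=6$. If $w\ge7$, then $\prod\pi(w_i)\le2^{w-2-n}$, so
$u|\Gamma|_{p'}\le4(p-1)w2^{w-3}<p^{w-2}$. Now apply Lemma~\ref{lem:crit}.
\end{proof}

\begin{prop}   \label{prop:E8}
 Let $L=E_8(q)$ and $p=5$, and let $s$ be isolated. Then every reduced block $b$ in
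 $\cE_5(L,s)$ is $m$-bounded.
\end{prop}

\begin{proof}
Let $t$ be a $5$-element centralising $s$. If $st$ is not isolated, then the
characters in $\cE(L,st)$ are, up to sign, Lusztig induced from a proper Levi
subgroup. By \cite{GH}, applied to that subgroup, their restrictions to $5$-regular
elements lie in the span of those of $\cE(L,s)$. The element $st$ is isolated only
if $t=1$, or if $s=1$ and $t$ lies in the unique class with centraliser of type
$A_4^2$. As $|\cE(L,s)|\le166$, we get $\ell(b)\le166+49=215$.

By \cite{En00} and \cite[Thm.~1.2]{KM}, the block $b$ is labelled by an $e$-cuspidal
pair $(\bK,\lambda)$, and $P$ is an extension of $A=Z(\bK)^F_5$ by a Sylow
$5$-subgroup of its relative Weyl group $W$. So $5$ divides $|W|$. The centraliser
of $s$ has type
$$E_8,\ D_8,\ E_7A_1,\ A_8,\ E_6A_2,\ D_5A_3,\ A_7A_1\ \text{ or }\ A_5A_2A_1.$$
The $e$-cuspidal pairs for these leave two possibilities. Either $e\le2$, the group
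$\bK^F$ is a torus of order $(q\mp1)^8$, and $W$ is a Weyl group. Or $e=4$, $s=1$,
the group $\bK^F$ is a torus of order $(q^2+1)^4$, and $W=G_{31}$. As in
Lemma~\ref{lem:A}, the group $A$ is characteristic and self-centralising in $P$.

In both cases $W/[W,W]$ has exponent~$2$. Since $\Out(L)$ is cyclic,
$|\cO_1:\cO_0|\le2$ and $\hat W/W$ is cyclic. In the first case $\hat W$ acts on
$\Omega_1(A)$ through $\FF_5^\times W(E_8)$, whose elements have order at most
$120$. So $\ell(b)|\Gamma|_{5'}\le215\cdot240<5^8$. In the second case $G_{31}$ is
self-normalising in $\GL_4(5)$, so $\ell(b)|\Gamma|_{5'}\le430<5^4$. Apply
Lemma~\ref{lem:crit} with $\Delta=1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\subsection{Towards small primes}

We now let $p$ be arbitrary and make no use of the weight conjecture.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $b$ be a block of non-central defect of a universal covering group $L$. By
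Theorem~\ref{thm:red} and Lemma~\ref{lem:crit} it suffices to bound $\ell(b)$ and
$|\Gamma|_{p'}$ by a fixed power of $m=m(b)\ge p$. We may ignore finitely many
groups. Then $Z(L)$ is $2$-generated, so $p^{s(P)}\le m^3$.

For alternating groups $|\Gamma|\le2$. For groups of Lie type, including the Suzuki
and Ree groups, apply Lemma~\ref{lem:aut} with $A=P$. Then $\hat W$ is
$p$-solvable, and a Hall $p'$-subgroup acts faithfully on $P/\Phi(P)$. So it has
order less than $|P/\Phi(P)|^2$ by \cite{PP}. Hence $|\Gamma|_{p'}\le6m^6$.

For alternating groups, Suzuki and Ree groups, and in defining characteristic, we
have $\ell(b)\le p^{s(P)}$ by \cite[Props.~5.2, 6.1, 6.5]{MR}. In the remaining cases
choose $\tilde b$ and $s$ as in Section~\ref{sub:cross}, with $\tilde L/L$
$2$-generated, so that $p^{s(\tilde b)}\le m^5$. The diagonal automorphisms have at
most $\ell(\tilde b)$ orbits on $\Theta$. These have length at most $4$ outside type
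$A$. In type $A$ they have length at most $s(\tilde b)|\Gamma|_{p'}$, by
\cite{KT,De} as in the proof of Proposition~\ref{prop:SL}. So it remains to bound
$\ell(\tilde b)$.

Suppose that $\bG$ has rank at most $8$. Let $t$ be a $p$-element centralising $s$,
and let $\mathbf C$ be the centraliser of $st$ in the dual group. The characters in
$\cE(\tilde L,st)$ are, up to sign, Lusztig induced from a Levi subgroup dual to the
centraliser of $Z^\circ(\mathbf C)$. So their restrictions to $p$-regular elements
depend only on $\mathbf C$ and on $tZ^\circ(\mathbf C)$. Up to conjugacy fixing $s$
there are boundedly many such pairs, and Lusztig series have bounded size. Thus
$\ell(\tilde b)$ is bounded by an absolute constant.

Otherwise $\bG$ is classical. For odd $p$, facts (1) and (2) together with
\cite[Lemmas~5.1, 6.8]{MR} give $\ell(\tilde b)=k(W^\circ)\le p^{s(\tilde b)}$. For
$p=2$ the centraliser of $s$ is a Levi subgroup. By \cite[Thm.~7.7]{BDR} and
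\cite[Thm.~13]{CE93}, the block $\tilde b$ is Morita equivalent to the principal block
of the dual Levi subgroup $\bH^F$, with isomorphic defect groups. Let $r$ be the sum
of the ranks of the simple components of $\bH$, one from each $F$-orbit. Then
$s(\tilde b)\ge r/2$. By \cite[Prop.~2.4]{Ge}, $\ell(\tilde b)$ is the number of
unipotent classes of $\bH^F$, and this is at most $2^{3r}$ by \cite[Lemma~6.9]{MR}.
\end{proof}

\end{document}
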